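\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\pe}{\mathfrak{p}}
\newcommand{\qe}{\mathfrak{q}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Double covers of Mordell curves of rank one]{Effective determination of rational points on double covers of Mordell curves of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effective Mordell problem for covers of the elliptic curves $E_D\colon y^2=x^3+D$.
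Let $D$ satisfy two local conditions, which hold for $50/91$ of all sixth-power-free integers, and suppose that $E_D(\Q)$ has rank one.
We give an algorithm which finds all rational points on any double cover of $E_D$ branched at a rational point, whatever the genus of the cover and the rank of its Jacobian.
The proof rests on a Jacobi symbol identity for division values over the Eisenstein integers.
The identity also shows that, in every elliptic divisibility sequence on these curves, all terms of prime index outside an explicit finite set have a primitive divisor of odd multiplicity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $D$ be a non-zero sixth-power-free integer, and consider the Mordell curve
\[
    E_D\colon y^2=x^3+D
\]
with origin $O$.
For $P\in E_D(\Q)\setminus\{O\}$, write the denominator of $x(P)$ as $B(P)^2$ with $B(P)>0$.
If $P$ has infinite order, the integers
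\[
    B_n=B(nP)\qquad(n\geq 1)
\]
form the elliptic divisibility sequence of $P$.
A prime factor of $B_n$ is called primitive if it divides no earlier term.
For a finite set $S$ of primes, we call a positive integer an \emph{$S$-square} if its valuation is even at every prime outside $S$.
The rational points of a double cover of $E_D$ branched at $O$ lie above points $P$ for which $B(P)$ is an $S$-square, with $S$ depending only on the cover.
The following results show that there are finitely many such $P$.

\begin{thm}\label{thm:known}
\begin{enumerate}
    \item \cite[Theorem 2]{DG95}
    Let $k,l,m$ be positive integers with $1/k+1/l+1/m<1$, and let $\alpha,\beta,\gamma$ be non-zero integers.
    Then $\alpha x^k+\beta y^l=\gamma z^m$ has finitely many integer solutions with $\gcd(x,y,z)=1$.
    \item \cite{ERS07}
    For fixed $k\geq 2$, an elliptic divisibility sequence contains finitely many $k$-th powers.
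\end{enumerate}
\end{thm}

Both statements are deduced from Faltings's theorem \cite{Fal83}, and their proofs do not tell us when all the solutions have been found.
They are thus instances of the effective Mordell problem, which asks for an algorithm computing $X(\Q)$ for a curve $X$ of genus at least $2$.
The problem is open even when $X$ is a double cover of an elliptic curve of rank one.
The method of Dem'janenko and Manin would need two independent maps to that elliptic curve.
Chabauty's method and its refinements, such as \cite{Bru03}, need bounds for further Mordell--Weil ranks, and are not known to terminate in general.
Alp\"oge \cite{Alp21} solved the problem for curves mapping to Hilbert modular stacks over totally real fields of odd degree.

For the multiplicative group, squares in divisibility sequences can sometimes be excluded by quadratic reciprocity alone.

\begin{thm}[\cite{Ter77}]\label{thm:Terjanian}
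Let $u,v$ be distinct coprime positive integers with $u\equiv v\equiv 1\pmod 4$, and put $U_n=(u^n-v^n)/(u-v)$.
Then $\leg{U_m}{U_n}=\leg{m}{n}$ for all coprime odd positive integers $m,n$.
\end{thm}

Rotkiewicz \cite{Rot83} extended this to Lehmer sequences, and Granville \cite{Gra12} used Jacobi symbols to find primitive divisors of odd multiplicity in certain Lucas sequences.
Elliptic divisibility sequences have primitive divisors at all large indices \cite{Sil88}.
Cornelissen and Zahidi \cite{CZ07} raised the question of primitive divisors of odd multiplicity in such sequences, and obtained partial results for particular curves and indices.

The purpose of this paper is to prove an elliptic analogue of Theorem~\ref{thm:Terjanian} and to deduce a new case of the effective Mordell problem.
We call a sixth-power-free integer $D$ \emph{admissible} if
\begin{itemize}
    \item $v_2(D)$ is odd, or $D\equiv 3,5,7\pmod 8$; and
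    \item $D$ is not a cube in $\Q_3$.
\end{itemize}
Among sixth-power-free integers these conditions have densities $5/7$ and $10/13$, so the admissible ones have density $50/91$.
Examples are $D=\pm2,\pm3,\pm5,\pm6,7$.
For admissible $D$, the group $E_D(\Q)$ is torsion-free (Lemma~\ref{lem:local}).

\begin{thm}\label{thm:main}
There is an algorithm which computes $X(\Q)$ from the following data:
\begin{enumerate}
    \item an admissible integer $D$ such that $E_D(\Q)$ has rank one;
    \item a smooth projective geometrically connected curve $X$ over $\Q$ and a non-constant morphism $f\colon X\to E_D$ over $\Q$;
    \item a point $Q_0\in E_D(\Q)$ such that all ramification indices of $f$ above $Q_0$ are even.
\end{enumerate}
\end{thm}

In particular, the theorem applies to every double cover of $E_D$ branched at a rational point.
The other branch points are arbitrary, and nothing is assumed about the rest of the Jacobian of $X$.
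Theorem~\ref{thm:main} comes from the following result, which has no hypothesis on the rank.

\begin{thm}\label{thm:EDS}
Let $D$ be admissible, let $P\in E_D(\Q)\setminus\{O\}$, and put $B_n=B(nP)$.
\begin{enumerate}
    \item\label{it:prime}
    Let $p\nmid 6DB_1$ be a prime. If $p=7$, assume that $D\not\equiv 5\pmod 7$.
    Then $B_p$ has a primitive prime divisor $q\nmid 6pDB_1$ with $v_q(B_p)$ odd.
    \item\label{it:Ssquare}
    Let $S$ be a finite set of primes containing the prime factors of $6DB_1$, and put $q_0=\max S$.
    If $B_n$ is an $S$-square, then every prime factor of $n$ is at most $(\sqrt{q_0}+2)^2$.
    Moreover, the set of all such $n$ can be computed from $D$, $P$ and $S$.
\end{enumerate}
\end{thm}

In small cases the argument can be carried out by hand.

\begin{cor}\label{cor:D2}
The only integer solutions of
\[
    y^2=x^3+2z^{12}
\]
with $z\neq0$ and $\gcd(x,z)=1$ are $(x,y,z)=(-1,\pm1,\pm1)$.
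\end{cor}

Our strategy is as follows.
The curve $E_D$ has complex multiplication by $\calO=\Z[\omega]$, where $\omega$ is a primitive cube root of unity.
So there is a division function $\psi_\mu$ for each non-zero $\mu\in\calO$.
For $\mu$ prime to $6$, we rescale $\psi_\mu(P)$ to an element $W_\mu\in\calO$ (see \eqref{eq:W}).
We then apply Hilbert reciprocity in the algebra generated by the $\nu$-torsion.
This algebra has no real places, and admissibility forces every rational point to be close to $O$ at the places above $2$ and $3$.
Consequently only the places above $\nu$ contribute, and we obtain the following identity of quadratic Jacobi symbols in $\calO$.

\begin{thm}\label{thm:law}
Let $D$ be admissible and let $P\in E_D(\Q)\setminus\{O\}$.
Let $\mu,\nu\in\calO$ be coprime non-units, both prime to $6$, with $\Nm\mu\equiv1\pmod4$.
Then $W_\nu$ is prime to $2W_\mu$, and
\[
    \leg{W_\mu}{W_\nu}=\leg{\mu}{\nu}.
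\]
\end{thm}

If $\nu$ is prime, we can choose $\mu$ so that the right-hand side is $-1$. Then $W_\nu$ cannot generate the square of an ideal.

\begin{rem}
The effective Mordell problem remains open in general, and so does the question of primitive divisors of odd multiplicity at all large indices.
Our method does not treat elliptic curves without complex multiplication, fibres with odd ramification, or Mordell--Weil groups of higher rank.
In Theorem~\ref{thm:EDS}\,(\ref{it:Ssquare}), the bound for the prime factors of $n$ is explicit.
Their exponents are bounded by a search, and Theorem~\ref{thm:known} is used only to show that the search stops.
\end{rem}

\begin{rem}
Over $\overline{\Q}$, the construction of Bogomolov and Tschinkel \cite{BT02} gives an \'etale cover of our curve $X$ which maps to a Shimura curve.
It is the pull-back along an isogeny of degree $3$ onto $E_D$, whose kernel is real exactly when $D<0$.
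For $D<0$, the modular method of \cite{Alp21} may therefore give another proof of Theorem~\ref{thm:main}, possibly without the rank hypothesis; we have not pursued this.
For $D>0$ the fibres of this cover are not totally real.
\end{rem}

\subsection*{Organization of this paper}
Section~\ref{subsec:geometry} describes the division functions as binary forms with unit resultants, and Section~\ref{subsec:arithmetic} collects the standard arithmetic facts that we need.
Theorem~\ref{thm:law} is proved in Section~\ref{sec:law}.
Sections~\ref{subsec:prime} and~\ref{subsec:Ssquares} treat the two parts of Theorem~\ref{thm:EDS}.
Section~\ref{subsec:reduction} relates $X(\Q)$ to $S$-squares, and Section~\ref{subsec:completion} finishes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:D2}.

\section{Preliminaries}\label{sec:prelim}

Put $E=E_D$, $K=\Q(\omega)$ and $\delta=1+2\omega$, so that $\delta^2=-3$.
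The ring $\calO$ is a principal ideal domain. The prime $2$ is inert in it, and $\calO^\times$ is the group of sixth roots of unity.
We write $\Nm$ for the norm from $K$ to $\Q$.

\subsection{Geometry}\label{subsec:geometry}

Let $\calO$ act on $E$ by $[\omega](x,y)=(\omega x,y)$.
The function $t=x/y$ is a uniformizer at $O$. We have $x=t^{-2}+\cdots$ and $t\circ[\mu]=\mu t+\cdots$.

Let $\mu\in\calO$ be non-zero.
The sum of the points of $E[\mu]$ is fixed by $[-1]$ and by $[\omega]$, so it is $O$.
Hence there is a unique $\psi_\mu\in K(E)$ with
\[
    \operatorname{div}\psi_\mu=\sum_{T\in E[\mu]}(T)-(\Nm\mu)(O),\qquad \psi_\mu=\mu\, t^{1-\Nm\mu}+\cdots.
\]
For $\mu\in\Z$ this is the usual division polynomial.
See \cite{Str08} for divisibility sequences indexed by endomorphisms.

If $\mu$ is prime to $6$, then $\calO^\times$ acts freely on $E[\mu]\setminus\{O\}$, because $1-\zeta$ divides $6$ for each $\zeta\in\calO^\times\setminus\{1\}$.
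Let $\Sigma_\mu$ be a set of representatives of the orbits. It has
\[
    d(\mu)=\frac{\Nm\mu-1}{6}
\]
elements. The values $x(T)^3$ for $T\in\Sigma_\mu$ are distinct.

\begin{lem}\label{lem:psi}
\begin{enumerate}
    \item If $\mu$, $\rho$ and $\mu\pm\rho$ are non-zero, then
    \begin{equation}\label{eq:addition}
        \psi_{\mu+\rho}\,\psi_{\mu-\rho}=\psi_\mu^2\,\psi_\rho^2\,\bigl(x\circ[\rho]-x\circ[\mu]\bigr).
    \end{equation}
    \item If $\mu$ is prime to $6$, then $\psi_\mu=\mu\prod_{T\in\Sigma_\mu}(x^3-x(T)^3)$.
\end{enumerate}
\end{lem}

\begin{proof}
The divisor of $x\circ[\rho]-x\circ[\mu]$ is $[\mu+\rho]^*(O)+[\mu-\rho]^*(O)-2[\mu]^*(O)-2[\rho]^*(O)$.
So the two sides of \eqref{eq:addition} have the same divisor. Both have leading coefficient $\mu^2-\rho^2$ at $O$.
For (2), the zeros of $x^3-x(T)^3$ are the six points in the orbit of $T$, and we again compare divisors and leading coefficients.
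\end{proof}

Put $\kappa=4\delta^3D$. Its square $-432D^2$ is the discriminant of $E$.
We use the following coordinate on $E/\calO^\times\cong\bbP^1$:
\[
    \tau=\frac{x^3+28D}{\kappa}=\frac{y^2+27D}{\kappa}.
\]
For $\mu$ prime to $6$, define a separable binary form of degree $d(\mu)$ by
\[
    F_\mu(U,V)=\mu\prod_{T\in\Sigma_\mu}\bigl(U-\tau(T)V\bigr)\in K[U,V].
\]
By Lemma~\ref{lem:psi}, we have
\begin{equation}\label{eq:F}
    \psi_\mu=\kappa^{d(\mu)}F_\mu(\tau,1),\qquad F_\mu(1,0)=\mu.
\end{equation}

The next lemma says that $\tau$ is a good coordinate at every prime, including $2$ and $3$.
Let $v$ be a non-archimedean valuation of $\overline{\Q}$.
Since $j(E)=0$ is integral, $E$ has a Weierstrass model with good reduction at $v$ over a finite extension of $K$.
Denote its coordinates by $x',y'$. Then $x=u^2x'+r$ with $v(u^6)=v(\kappa)$.
Write $R\mapsto\widetilde R$ for reduction on this model.
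Endomorphisms extend to the model, so the kernel of reduction is an $\calO$-submodule of $E(\overline{\Q})$.

\begin{lem}\label{lem:reduction}
\begin{enumerate}
    \item The function $\tau$ is a cubic polynomial in $x'$ with $v$-integral coefficients, and its leading coefficient is a $v$-unit.
    In particular, $v(\tau(R))<0$ if and only if $\widetilde R=\widetilde O$.
    \item If $\tau(R)$ and $\tau(R')$ have the same reduction in $\bbP^1$, then $R$ and $[\zeta]R'$ have the same reduction for some $\zeta\in\calO^\times$.
    \item For non-zero $\mu\in\calO$, we have $\sum_T v\bigl(x'(T)/y'(T)\bigr)=v(\mu)$, where $T$ runs over the points of $E[\mu]\setminus\{O\}$ with $\widetilde T=\widetilde O$.
    In particular, reduction is injective on $E[\mu]$ if $v(\mu)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For any $R'\neq O$ we have
\begin{equation}\label{eq:difference}
    \tau-\tau(R')=\frac{u^6}{\kappa}\prod_{j=0}^{2}\bigl(x'-x'([\omega^j]R')\bigr).
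\end{equation}

(1) If $v(3)=0$, take $R'=(0,\sqrt D)$. This point has order $3$, and $\tau(R')=7/\delta^3$.
If $v(3)>0$, take a point $R'$ of order $2$. Then $\tau(R')=-\delta^3/4$.
In both cases $\tau(R')$ is $v$-integral.
The order of $R'$ is prime to the residue characteristic, so the numbers $x'([\omega^j]R')$ are $v$-integral too.
Now \eqref{eq:difference} gives the claim.

(2) If the common reduction is $\infty$, apply (1).
Otherwise $x'(R)$ and all $x'([\omega^j]R')$ are $v$-integral by (1).
By \eqref{eq:difference}, $x'(R)$ is congruent to some $x'([\omega^j]R')$.
So $R$ has the same reduction as one of $\pm[\omega^j]R'$.

(3) In the parameter $z=-x'/y'$ of the formal group, $[\mu]$ is a power series $\mu z+\cdots$ with integral coefficients.
Its reduction is non-zero, since $\mu$ divides $\Nm\mu$ and the formal group has finite height.
Its non-zero roots in the open unit disc are simple, and they are the parameters of the points $T$ in the statement.
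By the Weierstrass preparation theorem, their valuations add up to $v(\mu)$.
\end{proof}

\begin{lem}\label{lem:resultant}
Let $\mu,\nu\in\calO$ be non-units prime to $6$.
\begin{enumerate}
    \item The coefficients of $F_\mu$ lie in $\calO$ and generate the unit ideal.
    \item If $\mu$ and $\nu$ are coprime, then $\Res(F_\mu,F_\nu)\in\calO^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a valuation $v$ as above.

(1) The smallest valuation of a coefficient of $F_\mu$ is
\[
    v(\mu)+\sum_{T\in\Sigma_\mu}\min\{0,v(\tau(T))\}.
\]
By Lemma~\ref{lem:reduction}\,(1), only points with $\widetilde T=\widetilde O$ contribute. For these we have $v(\tau(T))=-6v(x'(T)/y'(T))$.
Each orbit has six points, so the displayed expression vanishes by Lemma~\ref{lem:reduction}\,(3).

(2) Suppose that the reductions of $F_\mu$ and $F_\nu$ have a common zero in $\bbP^1$.
By Lemma~\ref{lem:reduction}\,(2), there are non-zero points $T\in E[\mu]$ and $T'\in E[\nu]$ with the same reduction.
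This reduction is killed by $\mu$ and by $\nu$, so it is $\widetilde O$.
Then Lemma~\ref{lem:reduction}\,(3) gives $v(\mu)>0$ and $v(\nu)>0$, a contradiction.
\end{proof}

\subsection{Arithmetic}\label{subsec:arithmetic}

The following facts are standard; see \cite[Chapters III--V and VII]{Sil09}.

\begin{lem}\label{lem:standard}
Let $P\in E(\Q)$ have infinite order, and let $q$ be a prime.
\begin{enumerate}
    \item If $q\mid B_m$, then $v_q(B_{mk})=v_q(B_m)+v_q(k)$, provided that $q\nmid 6D$ or $q\nmid k$.
    \item If $q\nmid 6DB_1$, let $r(q)$ be the order of $P$ in $E(\F_q)$.
    Then $2\leq r(q)\leq(\sqrt q+1)^2$, and $q\mid B_n$ if and only if $r(q)\mid n$.
    Moreover, $v_q(\psi_n(P))=v_q(B_n)$ for all $n\geq1$.
    \item If $q\nmid 6D$ and $q\equiv2\pmod3$, then $\#E(\F_q)=q+1$.
\end{enumerate}
\end{lem}

A direct count gives $\#E(\F_7)=12,9,13,3,7,4$ for $D\equiv1,2,3,4,5,6\pmod 7$, respectively.

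For $\alpha,\beta\in\calO$ with $\beta$ prime to $2\alpha$, the Jacobi symbol is
\[
    \leg{\alpha}{\beta}=\prod_{\pe\mid\beta}\leg{\alpha}{\pe}^{v_\pe(\beta)},
\]
where $\leg{\cdot}{\pe}$ is the quadratic character of $\calO/\pe$.
We write $(\ ,\ )_k$ for the quadratic Hilbert symbol of a local field $k$, and use the following properties; see \cite[Chapter XIV]{Ser79}.

\begin{lem}\label{lem:Hilbert}
\begin{enumerate}
    \item Over a number field, the product of the Hilbert symbols of two non-zero elements over all places is $1$.
    \item Let $k$ be non-archimedean with normalized valuation $w$, and let $\varepsilon\in k$ be a unit.
    If the residue characteristic is odd, then $(\varepsilon,\beta)_k=\chi(\varepsilon)^{w(\beta)}$, where $\chi$ is the quadratic character of the residue field.
    If the residue characteristic is $2$ and $\beta\equiv1\pmod4$, then $k(\sqrt\beta)/k$ is unramified, so $(\varepsilon,\beta)_k=1$.
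    \item For a finite extension $k'/k$ and elements $\alpha\in k'^\times$ and $\beta\in k^\times$, we have $(\alpha,\beta)_{k'}=(\Nm_{k'/k}\alpha,\beta)_k$.
\end{enumerate}
\end{lem}

Finally, we need Weil's bound \cite[Theorem 5.41]{LN97}.
If $p$ is odd, $\chi$ is the quadratic character of $\F_p$, and $g\in\F_p[x]$ is monic, squarefree and non-constant, then
\begin{equation}\label{eq:Weil}
    \Bigl|\sum_{x\in\F_p}\chi(g(x))\Bigr|\leq(\deg g-1)\sqrt p.
\end{equation}

\section{Proof of the reciprocity law}\label{sec:law}

We first show that a Jacobi symbol of two binary forms has the same value at $(1,0)$ as at any point $2$-adically close to $(1,0)$.
We then check that the rational points of $E$ give such points.

\subsection{Jacobi symbols of binary forms}\label{subsec:forms}

It is known that Jacobi symbols of values of two coprime forms are governed by finitely many local conditions; see for instance \cite{Hel04}.
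That the formulas become especially simple over a totally complex field goes back to Kubota \cite{Kub66}.
We need the following exact version.

\begin{prop}\label{prop:forms}
Let $F,G\in\calO[U,V]$ be forms of positive degree with $\Res(F,G)\in\calO^\times$.
Assume that $\deg F$ is even, that $G$ is separable, and that $G(1,0)$ is prime to $2$.
Let $a\in\Z$ and $b\in4\calO$ be coprime.
Then $G(a,b)$ is prime to $2F(a,b)$, and
\[
    \leg{F(a,b)}{G(a,b)}=\leg{F(1,0)}{G(1,0)}.
\]
\end{prop}

\begin{proof}
Since the resultant is a unit, $F$ and $G$ take coprime values at coprime pairs.
Also $a$ is odd, and $G(a,b)\equiv G(1,0)a^{\deg G}\pmod4$. So both symbols are defined.

Let $L=K[U]/(G(U,1))$, and let $\theta$ be the class of $U$. The algebra $L$ is a product of totally complex number fields.
The elements
\[
    \alpha=F(\theta,1),\qquad\beta=a-b\theta
\]
are invertible in $L$. By Lemma~\ref{lem:Hilbert}\,(1), we have
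\begin{equation}\label{eq:product}
    \prod_w(\alpha,\beta)_{L_w}=1,
\end{equation}
where $w$ runs over the normalized discrete valuations of the factors of $L$.

\smallskip
\emph{Odd places.}
Let $\pe\nmid2$ be a prime of $\calO$, and let $w\mid\pe$ have residue degree $f_w$.
Put $(\theta_0,\theta_1)=(\theta,1)$ if $w(\theta)\geq0$, and $(\theta_0,\theta_1)=(1,\theta^{-1})$ otherwise.
Since $G(\theta_0,\theta_1)=0$ and the resultant is a unit, $F(\theta_0,\theta_1)$ is a $w$-unit.
Let $\varepsilon_w=\pm1$ be its quadratic character in the residue field of $w$.
For a coprime pair $(a',b')\in\calO^2$ with $G(a',b')\neq0$, put
\[
    i_w(a',b')=w(a'\theta_1-b'\theta_0)\geq0.
\]
As $\deg F$ is even, $\alpha$ is $F(\theta_0,\theta_1)$ times a square.
Moreover, $w(\beta)=i_w(a,b)-i_w(1,0)$.
Hence Lemma~\ref{lem:Hilbert}\,(2) gives
\begin{equation}\label{eq:tame}
    (\alpha,\beta)_{L_w}=\varepsilon_w^{\,i_w(a,b)}\,\varepsilon_w^{\,i_w(1,0)}.
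\end{equation}

The form $G$ is primitive, and so is each of the norm forms $\Nm_{L_w/K_\pe}(\theta_1U-\theta_0V)$.
By Gauss's lemma, $G$ is the product of these forms over all $w\mid\pe$, up to a $\pe$-adic unit. Therefore
\[
    \sum_{w\mid\pe}f_w\,i_w(a',b')=v_\pe(G(a',b')).
\]
If $i_w(a',b')>0$, then $(\theta_0,\theta_1)$ is proportional to $(a',b')$ modulo $w$.
Using again that $\deg F$ is even, we get $\varepsilon_w=\leg{F(a',b')}{\pe}^{f_w}$ in this case.
Taking the product over all odd places, we find
\[
    \prod_{w\nmid2}\varepsilon_w^{\,i_w(a',b')}=\leg{F(a',b')}{G(a',b')}
\]
for $(a',b')=(a,b)$ and for $(a',b')=(1,0)$. By \eqref{eq:tame}, it follows that
\begin{equation}\label{eq:odd}
    \prod_{w\nmid2}(\alpha,\beta)_{L_w}=\leg{F(a,b)}{G(a,b)}\leg{F(1,0)}{G(1,0)}.
\end{equation}

\smallskip
\emph{Places above $2$.}
Let $w\mid2$. Since $G(1,0)$ is prime to $2$, the element $\theta$ is $w$-integral, and so $\alpha$ is a $w$-unit.
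We have $\beta/a\equiv1\pmod4$. Hence $(\alpha,\beta)_{L_w}=(\alpha,a)_{L_w}$ by Lemma~\ref{lem:Hilbert}\,(2).
The norm
\[
    \Nm_{L/K}\alpha=\pm\Res(F,G)\,G(1,0)^{-\deg F}
\]
is a square times some $\zeta\in\calO^\times$.
Let $K_2$ be the completion of $K$ at $2$.
Since $a\in\Q$, we may apply Lemma~\ref{lem:Hilbert}\,(3) twice to get
\[
    \prod_{w\mid2}(\alpha,\beta)_{L_w}=(\zeta,a)_{K_2}=(\Nm\zeta,a)_{\Q_2}=1.
\]
Together with \eqref{eq:product} and \eqref{eq:odd}, this proves the proposition.
\end{proof}

\subsection{The integers $W_\mu$}\label{subsec:W}

From now on, $D$ is admissible and $P\in E(\Q)\setminus\{O\}$.

\begin{lem}\label{lem:local}
We can write $\tau(P)=a/b$ with $a\in\Z$ and $b\in4\delta\calO$ coprime.
Moreover, $P$ has infinite order.
\end{lem}

\begin{proof}
Write $P=(x,y)$.

Suppose that $v_2(x^3/D)>0$. Then $y^2=D(1+x^3/D)$ shows that $v_2(D)$ is even, so $D$ is odd by admissibility.
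Thus $8$ divides $x^3$ in $\Z_2$, and $D\equiv y^2\equiv1\pmod8$. This is excluded, so $v_2(x^3/D)\leq0$.

Suppose that $v_3(y^2/D)\geq2$. Then $-x^3/D=1-y^2/D$ lies in $1+9\Z_3$, which consists of cubes.
Hence $D$ is a cube in $\Q_3$. This is also excluded, so $v_3(y^2/D)\leq1$.

It follows that the rational number
\[
    \delta\,\tau(P)=-\frac{x^3/D+28}{12}=-\frac{y^2/D+27}{12}
\]
has $2$-adic valuation at most $-2$ and $3$-adic valuation at most $0$.
Write it as $a/c$ in lowest terms. Then $4\mid c$ and $3\nmid a$, so we can take $b=\delta c$.

By Lemma~\ref{lem:reduction}\,(1), $P$ lies in the kernel of reduction both above $2$ and above $3$.
If $P$ had finite order, this order would be a power of $2$ and also a power of $3$, which is impossible.
\end{proof}

Fix $a$ and $b$ as in the lemma. For $\mu\in\calO$ prime to $6$, put
\begin{equation}\label{eq:W}
    W_\mu=F_\mu(a,b)=(b/\kappa)^{d(\mu)}\,\psi_\mu(P)\in\calO.
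\end{equation}
The element $b$ divides $\kappa B_1^6$. So $b/\kappa$ is a unit at every prime of $\calO$ not dividing $6DB_1$.

\begin{lem}\label{lem:W}
Let $n$ be a positive integer prime to $6DB_1$.
\begin{enumerate}
    \item The element $W_n$ is prime to $6DB_1$.
    \item If $q\nmid6DB_1$ is a prime and $\qe$ is a prime of $\calO$ above $q$, then $v_\qe(W_n)=v_q(B_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (2) follows from \eqref{eq:W} and Lemma~\ref{lem:standard}\,(2), as $q$ is unramified in $K$.

For (1), let $v$ be a valuation of $\overline{\Q}$ above a prime $q\mid6DB_1$.
We claim that $\widetilde P$ is killed by $6$.
For $q=2,3$ we have seen that $\widetilde P=\widetilde O$.
For $q\geq5$, use the good model $y'^2=x'^3+1$, where $x'=x/D^{1/3}$ and $y'=y/D^{1/2}$.
Suppose that $x'(P)$ and $y'(P)$ are both $v$-units. Then
\[
    3v_q(x(P))=v_q(D)=2v_q(y(P)).
\]
Since $D$ is sixth-power-free, all these numbers vanish. This contradicts $q\mid DB_1$.
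So $\widetilde P$ is the origin or has a zero coordinate, and the claim follows.

Now suppose that $v(W_n)>0$.
By Lemma~\ref{lem:resultant}\,(1), $\tau(P)$ has the same reduction as $\tau(T)$ for some $T\in E[n]\setminus\{O\}$.
By Lemma~\ref{lem:reduction}\,(2), we may assume that $\widetilde T=\widetilde P$.
Then $\widetilde T$ is killed by $6$ and by $n$, so $\widetilde T=\widetilde O$.
This contradicts Lemma~\ref{lem:reduction}\,(3), because $q\nmid n$.
\end{proof}

\subsection{Completion of proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
We have $\Nm\mu\equiv1\pmod{12}$, so $d(\mu)$ is even.
By Lemmas~\ref{lem:resultant} and~\ref{lem:local}, Proposition~\ref{prop:forms} applies to $F=F_\mu$ and $G=F_\nu$.
Using \eqref{eq:F}, we obtain
\[
    \leg{W_\mu}{W_\nu}=\leg{F_\mu(1,0)}{F_\nu(1,0)}=\leg{\mu}{\nu}.\qedhere
\]
\end{proof}

For example, let $D=2$ and $P=(-1,1)$, so that we may take $(a,b)=(55,\kappa)$.
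The prime $\pi=-1-3\omega$ has norm $7$, and $\psi_\pi=\pi x^3-8$.
Thus $W_\pi=-7+3\omega$, which is a prime of norm $79$.
We have $W_5=6989$, and indeed $\leg{6989}{79}=-1=\leg57$.

\section{Proof of main results}\label{sec:main}

We keep the notation of Section~\ref{subsec:W}.

\subsection{Terms of prime index}\label{subsec:prime}

Theorem~\ref{thm:law} immediately gives a prime factor of odd multiplicity.
Some more work is needed to find one that is different from the index.

\begin{proof}[Proof of Theorem~\ref{thm:EDS}\,(\ref{it:prime})]
If $q\nmid6DB_1$ divides $B_p$, then $r(q)=p$, so $q$ is primitive.
Assume, for a contradiction, that $v_q(B_p)$ is even for all $q\nmid6pDB_1$.
By Lemma~\ref{lem:W}, the valuation $v_\qe(W_p)$ is then even for every prime $\qe\nmid p$ of $\calO$.

Suppose first that $p\equiv2\pmod3$.
Then $r(p)$ is a divisor of $p+1$ greater than $1$, so $p\nmid B_p$.
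Hence $W_p$ generates the square of an ideal.
Choose $\mu\in\calO$ with $\mu\equiv1\pmod{12}$ and $\leg{\mu}{p}=-1$. This contradicts Theorem~\ref{thm:law}.

Suppose now that $p\equiv1\pmod3$, and write $p=\pi\overline\pi$.
By Gauss's lemma, $F_p=F_\pi H$ with $H\in\calO[U,V]$ primitive. The zeros of $H$ come from $E[p]\setminus E[\pi]$.
At a prime $\qe\nmid p$, reduction is injective on $E[p]$.
By Lemma~\ref{lem:reduction}\,(2), the forms $F_\pi$ and $H$ therefore have no common zero modulo $\qe$.
So $v_\qe(W_\pi)$ is either $0$ or $v_\qe(W_p)$, and is even in both cases.

Put $e=v_\pi(W_\pi)+v_{\overline\pi}(W_\pi)$, and let $\chi$ be the quadratic character of $\F_p$.
Let $m>1$ be an integer prime to $6p$. Theorem~\ref{thm:law} gives
\[
    \leg{W_m}{W_\pi}=\leg{m}{\pi}=\chi(m).
\]
Taking $\chi(m)=-1$, we see that $e>0$.
Since $W_\pi$ divides $W_p$, this implies $p\mid B_p$, that is, $r(p)=p$.
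As $p\geq7$, Hasse's bound gives $\#E(\F_p)<2p$. Hence $E(\F_p)$ is cyclic of order $p$ and is generated by $P$.
In particular, $\psi_k(P)$ is a rational $p$-adic unit for every positive integer $k$ prime to $p$.
Since $d(m)$ is even, \eqref{eq:W} shows that $\leg{W_m}{W_\pi}=\chi(\psi_m(P))^e$.
We conclude that $e$ is odd and that
\begin{equation}\label{eq:chi}
    \chi(\psi_m(P))=\chi(m)\qquad\text{for all $m>1$ prime to $6p$.}
\end{equation}

Let $\xi\in\F_p$ be a primitive cube root of unity.
The automorphism $(x,y)\mapsto(\xi x,y)$ acts on $E(\F_p)$ as multiplication by some $\lambda\in\F_p$ with $\lambda^2+\lambda+1=0$.
Note that $\lambda\neq0,\pm1$.
Given a non-zero point $R\in E(\F_p)$, choose integers $k,l$ with $k>l+1>1$ such that
\[
    kP=R\text{ in }E(\F_p),\qquad l\equiv\lambda k\pmod p,\qquad k\equiv1\pmod 6,\qquad l\equiv0\pmod6.
\]
Then $k\pm l$ are prime to $6p$.
By \eqref{eq:addition} and \eqref{eq:chi}, we get
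\[
    \chi\bigl((\xi-1)x(R)\bigr)=\chi\bigl(x(lP)-x(kP)\bigr)=\chi(k^2-l^2)=\chi(1-\lambda^2).
\]
So $\chi(x(R))$ takes the same non-zero value at all the $p-1$ non-zero points of $E(\F_p)$.
It follows from \eqref{eq:Weil} that
\[
    p-1=\Bigl|\sum_{x\in\F_p}\chi(x)\bigl(1+\chi(x^3+D)\bigr)\Bigr|
    =\Bigl|\sum_{x\in\F_p}\chi(x^4+Dx)\Bigr|\leq3\sqrt p.
\]
This forces $p=7$. Then $\#E(\F_7)=7$, so $D\equiv5\pmod7$, which we have excluded.
\end{proof}

\subsection{Terms which are $S$-squares}\label{subsec:Ssquares}

Let $S$ be as in Theorem~\ref{thm:EDS}\,(\ref{it:Ssquare}), and put
\[
    S_0=\{q\in S\mid q\nmid6DB_1\},\qquad M=12\prod_{q\in S_0}r(q).
\]
The next lemma allows us to ignore the primes of $S_0$ in Theorem~\ref{thm:law}.

\begin{lem}\label{lem:periodic}
Let $q\nmid6DB_1$ be a prime, and let $\qe$ be a prime of $\calO$ above $q$.
If $\mu\in\calO$ satisfies $\mu\equiv1\pmod{2r(q)}$, then $\psi_\mu(P)$ is a square in $K_\qe$.
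\end{lem}

\begin{proof}
Write $\mu=1+2\rho$ with $\rho\in r(q)\calO$. We may assume that $\rho\neq0$.
Applying \eqref{eq:addition} to $1+\rho$ and $\rho$ gives
\[
    \psi_\mu(P)=\psi_{1+\rho}(P)^2\,\psi_\rho(P)^2\,\bigl(x([\rho]P)-x([1+\rho]P)\bigr).
\]
Modulo $\qe$, the point $[\rho]P$ reduces to the origin, while $[1+\rho]P$ has the same reduction as $P$.
So $x([\rho]P)$ has negative valuation and $x([1+\rho]P)$ is integral.
The identity $x=(y/x)^2(1+D/x^3)^{-1}$ and Hensel's lemma show that $x([\rho]P)$ is a square in $K_\qe$.
By Hensel's lemma again, so is $x([\rho]P)-x([1+\rho]P)$.
\end{proof}

\begin{lem}\label{lem:oddexponent}
Suppose that $B_n$ is an $S$-square. If $p$ is a prime with $v_p(n)$ odd, then $p\in S$ or $p\mid M$.
\end{lem}

\begin{proof}
Suppose that $p\notin S$ and $p\nmid M$. Let $n'$ be the largest divisor of $n$ with no prime factor in $S$.
If $q\notin S$ divides $B_{n'}$, then $v_q(B_{n'})=v_q(B_n)$ by Lemma~\ref{lem:standard}\,(1).
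So $B_{n'}$ is an $S$-square.
By Lemma~\ref{lem:W}, every prime of $\calO$ at which $W_{n'}$ has odd valuation lies above a prime of $S_0$.

Let $\pi$ be a prime of $\calO$ above $p$.
By the Chinese remainder theorem, there is $\mu\in\calO$ which is a quadratic non-residue modulo $\pi$, and is congruent to $1$ modulo $M$ and modulo every other prime factor of $n'$ in $\calO$.
Since $v_\pi(n')=v_p(n)$ is odd, Theorem~\ref{thm:law} gives
\[
    \leg{W_\mu}{W_{n'}}=\leg{\mu}{n'}=-1.
\]
On the other hand, $d(\mu)$ is even.
By \eqref{eq:W} and Lemma~\ref{lem:periodic}, $W_\mu$ is a square in $K_\qe$ for every $\qe$ above a prime of $S_0$.
Hence the left-hand side is $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EDS}\,(\ref{it:Ssquare})]
Put $C_1=(\sqrt{q_0}+1)^2$ and $C_2=(\sqrt{q_0}+2)^2$. Suppose that $B_n$ is an $S$-square.
By Lemmas~\ref{lem:oddexponent} and~\ref{lem:standard}\,(2), the valuation $v_q(n)$ is even for every prime $q>C_1$.

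Suppose that $n$ has a prime factor $p>C_2$. Then $p\notin S$ and $p>7$.
By part (\ref{it:prime}), there is a prime $q\nmid6pDB_1$ with $v_q(B_p)$ odd.
We have $p=r(q)\leq(\sqrt q+1)^2$, so $q>C_1$.
Thus $q\notin S$, and $v_q(n/p)=v_q(n)$ is even.
Then
\[
    v_q(B_n)=v_q(B_p)+v_q(n/p)
\]
is odd, a contradiction. This proves the first assertion.

Let $S'\supset S$ be the set of all primes up to $C_2$.
For every divisor $m$ of $n$ and every prime $q\notin S'$, the valuation $v_q(B_m)$ is either $0$ or $v_q(B_n)$.
Hence $B_m$ is an $S'$-square for all $m\mid n$.

Only finitely many terms of the sequence are $S'$-squares.
Indeed, let $B_m=sz^2$, where $s$ is a product of distinct primes in $S'$.
Writing $mP=(A/B_m^2,C/B_m^3)$, we get
\[
    C^2=A^3+Ds^6z^{12},\qquad\gcd(A,z)=1.
\]
There are finitely many possibilities for $s$, and Theorem~\ref{thm:known}\,(1) applies to each of them.

So for each $p\in S'$ we can compute $B_p,B_{p^2},\dots$ in turn until we reach a term $B_{p^{j(p)}}$ which is not an $S'$-square.
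Then $p^{j(p)}\nmid n$. Therefore $n$ divides
\[
    \prod_{p\in S'}p^{\,j(p)-1},
\]
and it remains to test the divisors of this number.
\end{proof}

\subsection{Reduction to $S$-squares}\label{subsec:reduction}

The following lemma is a form of the Chevalley--Weil argument used in \cite{DG95}.
We include the proof to show that it is effective.

\begin{lem}\label{lem:CW}
Let $X$ be a smooth projective geometrically connected curve over $\Q$.
Let $f\colon X\to E$ be a non-constant morphism over $\Q$ whose ramification indices above $O$ are all even.
Then we can compute a finite set $S$ of primes and a finite set $Z\subset X(\Q)$ with the following property.
For all $R\in X(\Q)\setminus Z$, we have $f(R)\neq O$, and $B(f(R))$ is an $S$-square.
\end{lem}

\begin{proof}
The functions $t=x/y$ and $s=1/y$ are affine coordinates on $E$ around $O$, and both vanish at $O$.
By weak approximation, we can find $g\in\Q(X)^\times$ whose order at each closed point above $O$ is half the ramification index there.
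Then
\[
    h=\frac{t\circ f}{g^2}
\]
is a unit at every point above $O$.
So $h$ and $h^{-1}$ are integral over the local ring of $E$ at $O$, and their characteristic polynomials over $\Q(E)$ have coefficients in this ring.
Write these coefficients as $G_i(t,s)/G_0(t,s)$, where all the $G_i$ have integer coefficients and $G_0(0,0)\neq0$.

Let $S$ be the set of prime factors of $G_0(0,0)$.
Let $Z$ consist of the rational zeros and poles of $g$. It contains the rational points above $O$.
Take $R\in X(\Q)\setminus Z$ and a prime $q\notin S$ dividing $B=B(f(R))$.
At the point $f(R)$ we have $v_q(t)=v_q(B)$ and $v_q(s)=3v_q(B)$.
So $G_0(t,s)$ is a $q$-adic unit there, and the values of all the coefficients $G_i/G_0$ are $q$-integral.
Hence both $h(R)$ and $h(R)^{-1}$ are $q$-integral.
This gives $v_q(B)=2v_q(g(R))$.
\end{proof}

\subsection{Completion of proof}\label{subsec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
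After composing $f$ with a translation, we may assume that $Q_0=O$.
By Lemma~\ref{lem:local}, the group $E(\Q)$ is infinite cyclic.
We can find a non-zero point by a search.
A generator has canonical height at most that of this point, so a further finite search yields a generator $P$.

Take $S$ and $Z$ from Lemma~\ref{lem:CW}, and add the prime factors of $6DB_1$ to $S$.
By Theorem~\ref{thm:EDS}\,(\ref{it:Ssquare}), we can compute the finite set $\mathcal N$ of all $n\geq1$ for which $B_n$ is an $S$-square.
Then
\[
    X(\Q)\subset Z\cup\bigcup_{n\in\mathcal N}f^{-1}(\{nP,-nP\}),
\]
and we can list the rational points of this finite set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D2}]
The integer $D=2$ is admissible, and $E_2(\Q)$ is generated by $P=(-1,1)$ (see \cite{LMFDB}; the conductor is $1728$).
We have
\[
    B_1=1,\qquad B_2=2,\qquad B_3=3\cdot7,\qquad B_4=2^2\cdot71.
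\]
A solution gives a point $(x/z^4,y/z^6)=\pm nP$ with $B_n=z^2$. So it is enough to show that $n=1$.

By Lemma~\ref{lem:oddexponent} with $S=\{2,3\}$, the valuation $v_q(n)$ is even for every prime $q\geq5$.
We now use Lemma~\ref{lem:standard}\,(1).
If $n\equiv2\pmod4$, then $v_2(B_n)=1$.
If $4\mid n$, then $v_{71}(B_n)=1+v_{71}(n)$ is odd.
If $3\mid n$, then $v_7(B_n)=1+v_7(n)$ is odd.
Hence $n$ is prime to $6$.

Finally, suppose that a prime $p\geq5$ divides $n$.
Theorem~\ref{thm:EDS}\,(\ref{it:prime}) gives a prime $q\nmid6p$ with $v_q(B_p)$ odd.
Then $v_q(B_n)=v_q(B_p)+v_q(n)$ is odd, a contradiction. Therefore $n=1$.
\end{proof}

\end{document}
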